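\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\P{\mathbb P}\def\E{\mathbb E}
\def\F{\mathcal F}\def\C{\mathcal C}\def\1{\mathbf 1}\def\lt{\mathfrak l}

\title[Weak selection and coexistence in one dimension]{Weak Selection Cannot Maintain Coexistence in One-Dimensional Stochastic Reaction Diffusion Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the long-time behavior of the equation $\partial_tu=\frac12\Delta u+b(u)u(1-u)+\sqrt{\sigma(u)u(1-u)}\,\dot W$ on the line, assuming that it is unique in law with and without the drift. We prove that if $\|b\|_\infty$ is small, then every stationary law is a mixture of the constant states $0$ and $1$. Either one type invades at a positive speed, or interfaces have tight width and converge to annihilating Brownian motions. Symmetric balancing selection falls under the second alternative.

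The proof gives a general stability theorem for attractive one-dimensional systems close to a voter model. It implies noncoexistence for the one-dimensional Neuhauser--Pacala model of any range when the competition parameters are close to one. It also implies that the dual parity-preserving branching annihilating random walk dies out at small branching rates, as predicted by Cardy and T\"auber.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Stepping stone models describe colonies that are linked by migration. Gonz\'alez Casanova and Yang~\cite{GY} recently allowed both selection and offspring variance in a colony to depend on the local type frequency. Without mutation, and after a change of the unit of length, their scaling limits are the equations
\begin{equation}\label{eq:spde}
\partial_tu=\tfrac12\Delta u+b(u)u(1-u)+\sqrt{\sigma(u)u(1-u)}\,\dot W,\qquad x\in\R .
\end{equation}
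Their theorem concerns bounded time intervals. The basic question about long times is whether selection can keep both types in the population.

In an infinite well-mixed population, any selection in favor of the rare type does so. In space it competes with genetic drift, which creates large regions of a single type. In dimensions two and higher, arbitrarily weak selection still gives coexistence in the Lotka--Volterra model~\cite{CP,CMP}. In dimension one a threshold is expected. There the boundaries between types diffuse, annihilate in pairs and split into three. Cardy and T\"auber~\cite{CT} predicted that such parity-preserving systems die out when the splitting rate is small. Blath, Etheridge and Meredith~\cite{BEM} conjectured the corresponding threshold for the lattice stepping stone model with balancing selection. Sturm and Swart~\cite{SS} posed the problem for the Neuhauser--Pacala model and its relatives. To our knowledge, noncoexistence under weak selection has remained open outside special nearest-neighbor models.

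The main result of this paper, Theorem~\ref{thm:spde}, proves noncoexistence for~\eqref{eq:spde}. It covers every sufficiently small continuous $b$, with no condition on its sign or shape, and it identifies the large-scale behavior. We deduce it from a general statement, Theorem~\ref{thm:main}, which also applies to spin systems. This settles the problem for the Neuhauser--Pacala model near the voter model (Corollary~\ref{cor:NP}) and for its dual branching annihilating random walk (Corollary~\ref{cor:barw}).

\paragraph{Related work.}
For the neutral equation with Wright--Fisher noise, Tribe~\cite{Tribe} proved that the interface converges to a Brownian motion, and Mueller and Tribe~\cite{MT} studied its stationary law. The analogous results for voter models are due to Cox and Durrett~\cite{CD} and to Belhaouari, Mountford, Sun and Valle~\cite{BMSV}. Our treatment of the neutral case uses Tribe's support argument and the inversion count of~\cite{CD}.

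The closest result for~\eqref{eq:spde} with selection is that of Mueller, Mytnik and Ryzhik~\cite{MMR}. For $\sigma\equiv1$ they show that the right edge of the interface has a speed, and they find its first-order term as the selection strength $s$ tends to zero. For symmetric balancing selection this gives a speed $o(s)$. Theorem~\ref{thm:spde} shows that the speed is exactly zero for small $s$.

Coexistence under strong selection is proved for lattice models in~\cite{NP,BEM}. Extinction of branching annihilating random walk is known with one offspring and small branching rate~\cite{BG}, where parity is not preserved, and for a nearest-neighbor model with two offspring~\cite{Sud}. Swart~\cite{Swart} showed for a class of cancellative systems that a strong form of interface tightness implies noncoexistence. The irrelevance of weak branching, which drives our proof, was derived in the physics literature~\cite{CT,BW}. We make it rigorous by a compactness argument over scales, a device familiar from elliptic regularity theory~\cite{AL}.

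Section~\ref{sec:setup} states the two theorems. Section~\ref{sec:examples} applies the general one to lattice models, and Section~\ref{sec:spde} applies it to~\eqref{eq:spde}. Its proof occupies the remaining sections. Section~\ref{sec:prelim} contains preliminary estimates. Section~\ref{sec:limit} shows that certain sequences of systems converge to annihilating Brownian motions, and that they then satisfy four inequalities at the scale of the limit. Section~\ref{sec:scales} shows that these inequalities, known at all smaller scales, force the same convergence. Section~\ref{sec:conclusion} closes the induction. A support estimate is proved in the appendix.

\paragraph{Motivational example:}
The case to keep in mind is heterozygote advantage.

\begin{example}[Balancing selection]\label{ex:balancing}
For $s>0$ consider
\begin{equation}\label{eq:balancing}
\partial_tu=\tfrac12\Delta u+s\,u(1-u)(1-2u)+\sqrt{u(1-u)}\,\dot W .
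\end{equation}
Without noise, every solution other than $0$ and $1$ converges locally to $1/2$. With noise and small $s$, Theorem~\ref{thm:spde} shows that a finite patch of either type dies out, and that the mixed zone between two pure half-lines has tight width.

The heuristic reason is as follows. During a time $t$, a boundary splits into three about $st$ times. Three annihilating Brownian motions started close together all survive for a time $t$ with probability of order $t^{-3/2}$. A splitting that matters at time scale $t$ therefore has probability of order $st^{-1/2}$. To turn this count into a proof one has to recover the Brownian description at every scale, starting from arbitrarily dense configurations and with an unknown diffusion constant.
\end{example}

\section{Setup and main result}\label{sec:setup}

\subsection{Interfaces}
Let $\C=C(\R;[0,1])$, with the topology of locally uniform convergence. We identify a configuration in $\{0,1\}^\Z$ with its linear interpolation, and write $\C_\Z\subset\C$ for the set of these. Let $H\in\C_\Z$ be equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$.

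A state $u\in\C$ is \emph{pure} on an interval if it is identically $0$ or identically $1$ there. Its \emph{interface} $I(u)$ is the closure of $\{x:0<u(x)<1\}$, and its \emph{width} $w(u)$ is the diameter of $I(u)$. A state with bounded interface is a \emph{front} if it equals $1$ near $-\infty$ and $0$ near $+\infty$. It is an \emph{island} if it has the same value near $-\infty$ and $+\infty$. Put
\[
L(u)=\inf\{x:u(x)<1\},\qquad R(u)=\sup\{x:u(x)>0\}.
\]
Both are increasing in $u$, and $w=R-L$ for a front. For a process $(u_t)$ we write $L_t,R_t,w_t$ for these quantities. For the process started from $H$ we set
\[
S_t=\sup_{s\le t}\max\{R_s,-L_s\}.
\]

A \emph{step function} is a function $\eta:\R\to\{0,1\}$ with a finite set $I(\eta)$ of jumps. In the \emph{Brownian voter model} $(\eta_t)$ with diffusivity $D$, the jumps move as independent Brownian motions with variance $Dt$ and annihilate in pairs when they meet. We compare step functions and states with bounded interface by the metric
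\begin{equation}\label{eq:metric}
1\wedge d_{\rm Haus}(I(u),I(v))+\int e^{-|x|}|u(x)-v(x)|\,dx,
\end{equation}
in which the empty set is at infinite Hausdorff distance from all other sets. Thus $u^k\to\eta$ means that, for every $\varepsilon>0$ and all large $k$, $u^k$ equals $\eta$ outside the $\varepsilon$-neighborhood of $I(\eta)$.

For a Markov process with state space $E\in\{\C,\C_\Z\}$ and laws $(\P_u)_{u\in E}$, let
\[
\gamma(r,t)=\sup_{u\in E}\P_u\bigl(u_t\text{ is not pure on }[-r,r]\bigr).
\]

\begin{definition}\label{def:phases}
The process is \emph{diffusive} if the following hold for some $D>0$.
\begin{enumerate}[label=(\alph*)]
\item For every $r$, $\gamma(r,t)\to0$ as $t\to\infty$.
\item Started from an island, the process becomes constant in finite time almost surely.
\item For every front $u$ there is $C_u$ such that $\sup_t\P_u(w_t>y)\le C_u\,y^{-1/2}$ for all $y\geq1$.
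\item Let $\ell\to\infty$. Started from a front, $\ell^{-1}(L_{t\ell^2},R_{t\ell^2})_{t\ge0}$ converges in law, locally uniformly, to $\sqrt D(B_t,B_t)_{t\geq0}$, where $B$ is a Brownian motion. If the initial states satisfy $u^\ell(\ell\,\cdot)\to\eta_0$ for a step function $\eta_0$, then $u_{t\ell^2}(\ell\,\cdot)$ converges in law, for each $t>0$, to the Brownian voter model $\eta_t$ with diffusivity $D$.
\end{enumerate}
The process is \emph{invasive} if the following hold.
\begin{enumerate}[label=(\alph*),start=5]
\item Under $\P_H$, either $\liminf L_t/t>0$ almost surely or $\limsup R_t/t<0$ almost surely.
\item From every initial state, $u_t$ converges almost surely in $L^1_{\rm loc}$ to a limit in $\{0,1\}$.
\end{enumerate}
\end{definition}

By (a) or (f), in both cases every stationary law is a mixture of the point masses at $0$ and $1$. A process that is invariant under $u\mapsto1-u$ and under reflection cannot be invasive. Indeed, each alternative in (e) would then imply the other, whereas $L_t\le R_t$.

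\subsection{Main result: stochastic reaction--diffusion equations}
Let $b:[0,1]\to\R$ and $\sigma:[0,1]\to(0,\infty)$ be continuous. We call $(b,\sigma)$ \emph{well posed} if, for every initial state in $\C$, equation~\eqref{eq:spde} has a continuous $[0,1]$-valued weak solution that is unique in law.

\begin{thm}\label{thm:spde}
Suppose that $(0,\sigma)$ is well posed. There is $s_0=s_0(\sigma)>0$ with the following property. If $\|b\|_\infty\le s_0$ and $(b,\sigma)$ is well posed, then the solution of~\eqref{eq:spde} is either diffusive or invasive. In particular, every stationary law is concentrated on the constant states $0$ and $1$.

If in addition $b(1-u)=-b(u)$ and $\sigma(1-u)=\sigma(u)$, then the solution is diffusive.
\end{thm}

\begin{remark}
Well-posedness is also the standing hypothesis in~\cite{GY}. For constant $\sigma$ it holds for every continuous $b$: see~\cite{Shiga88} for constant $b$, \cite{MMR} for initial fronts, and~\cite{KT} in general. The theorem therefore applies to~\eqref{eq:balancing} without further assumptions. Well-posed equations with non-constant $\sigma$ are given in~\cite{AT}.
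\end{remark}

\begin{remark}
The change of scale $u(\ell^2t,\ell x)$ replaces $(b,\sigma)$ by $(\ell^2b,\ell\sigma)$. The theorem thus also says that, for fixed $b$, sufficiently strong noise excludes coexistence. The proof gives no explicit value of $s_0$.
\end{remark}

\subsection{A general stability result}
A \emph{system} is a c\`adl\`ag process on $E\in\{\C,\C_\Z\}$ that is strong Markov for its right-continuous filtration $(\F_t)$ and satisfies the following for some integer $\rho\ge1$.
\begin{enumerate}[label=(P\arabic*)]
\item The dynamics commutes with integer translations and with reflection. The states $0$ and $1$ are absorbing, and $S_t<\infty$ almost surely. If $u_{t-}$ is pure on $[x-\rho,x+\rho]$, then $u_t(x)=u_{t-}(x)$.
\item \emph{Monotonicity.} If $u\le v$, then $\P_u$ and $\P_v$ can be coupled so that $u_t\le v_t$ for all $t$.
\item \emph{Independence across gaps.} Let $v^1,\dots,v^n$ be independent copies of the process. Suppose that their initial interfaces are bounded, lie in increasing order and are more than $\rho$ apart. Suppose also that $v^i_0(+\infty)=v^{i+1}_0(-\infty)=:c_i$. Let $\tau$ be the infimum of the times at which $\sup I(v^i_t)+\rho>\inf I(v^j_t)$ for some $i<j$. Then the \emph{superposition} $\sum_iv^i_t-\sum_{i<n}c_i$, run until $\tau$ and then continued by the dynamics, is a copy of the process.
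\item For all $A,\delta>0$ there are $t,c>0$ such that $\P_u(u_t\equiv1\text{ on }[-A,A])\ge c$ whenever $\int_0^1u\ge\delta$. The same holds with the types exchanged.
\end{enumerate}
All systems considered together have the same $E$ and $\rho$. A \emph{dyadic} number is a power of two.

\begin{definition}\label{def:regular}
Let $\P^k$ be systems and let $\ell_k\to\infty$ be dyadic. The sequence $(\P^k,\ell_k)$ is \emph{regular} if the following hold.
\begin{enumerate}[label=(R\arabic*)]
\item There is $C$ such that $\limsup_k\ell_k^{-1}\|S_{t\ell_k^2}\|_{L^4(\P^k_H)}\le C\sqrt t$ for all $t\in(0,1]$.
\item For every $t>0$, $w_{t\ell_k^2}/\ell_k\to0$ in probability under $\P^k_H$.
\item For every $t>0$ and all islands $u^k$ with $w(u^k)=o(\ell_k)$, $\P^k_{u^k}(u_{t\ell_k^2}\text{ is constant})\to1$.
\item For every $t>0$, $\lim_{r\to0}\limsup_k\gamma_k(r\ell_k,t\ell_k^2)=0$.
\end{enumerate}
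A system $\P^0$ is \emph{neutral} if $(\P^0,2^k)$ is regular, if $2^{-k}R_{4^k}$ is asymptotically standard normal under $\P^0_H$, and if for each $t$ there is a probability measure $\pi_t$ such that $\E^0_u[u_t(0)]=\int u\,d\pi_t$ for all $u\in E$.
\end{definition}

We write $\P^k\to\P^0$ if, for all $\Lambda$ and $t$, the total variation distance between the laws of $(u_s)_{s\le t}$ under $\P^k_u$ and $\P^0_u$ tends to zero, uniformly over the states $u$ with $I(u)\subset[-\Lambda,\Lambda]$.

\begin{thm}\label{thm:main}
If $\P^0$ is neutral and the systems $\P^k$ satisfy $\P^k\to\P^0$, then $\P^k$ is diffusive or invasive for all sufficiently large $k$.
\end{thm}

\section{Spin systems and branching annihilating random walks}\label{sec:examples}

\subsection{Perturbed voter models}
Let $q$ be a symmetric irreducible probability kernel on $\Z$, supported on $\{\pm1,\dots,\pm r\}$. The voter model has flip rates $c^0(x,\xi)=\sum_yq(y-x)\1\{\xi(y)\ne\xi(x)\}$. An \emph{$\varepsilon$-perturbation} is an attractive spin system whose rates $c(x,\xi)$ depend only on $\xi|_{[x-r,x+r]}$, are invariant under translation and reflection, vanish at the two constant configurations, and satisfy $|c-c^0|\le\varepsilon$.

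\begin{cor}\label{cor:spin}
There is $\varepsilon_0=\varepsilon_0(q,r)>0$ such that every $\varepsilon_0$-perturbation is diffusive or invasive. It is diffusive if its rates are symmetric in the two types.
\end{cor}

\begin{proof}
Properties (P1)--(P3) hold with $\rho=2r+2$, because the rates are bounded and attractive and a site with a pure neighborhood cannot flip; see~\cite{Lig}. If $\varepsilon$ is below the smallest positive value of $q$, then every flip allowed in the voter model has a rate bounded below. Irreducibility of $q$ then gives (P4).

In the basic coupling with the voter model, a first discrepancy appears at rate at most $\varepsilon$ at each site within distance $r$ of the interface. The interface spreads no faster than a Poisson process. Hence $\varepsilon_k$-perturbations converge to the voter model when $\varepsilon_k\to0$.

It remains to show that the voter model is neutral, after a linear time change that makes the variance of its random walk equal to $t$. The formula for the mean follows from duality. By~\cite{BMSV}, if the kernel has mean zero and a finite moment of order greater than three, then under $\P_H$ each of $\ell^{-1}L_{t\ell^2}$ and $\ell^{-1}R_{t\ell^2}$ converges in law on path space to Brownian motion. This gives the normal limit and, since $L\le R$, also (R2). With Lemma~\ref{lem:monotone}(iii) below it gives (R1).

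Two dual walks started at neighboring sites fail to meet by time $t$ with probability at most $Ct^{-1/2}$. If $\xi_t(x)\neq\xi_t(x+1)$, then they have not met and one of them ends on a site of type $1$. By translation invariance,
\[
\P_\xi\bigl(\xi_t(x)\ne\xi_t(x+1)\bigr)\le Ct^{-1/2},\qquad
\sum_x\P_\xi\bigl(\xi_t(x)\ne\xi_t(x+1)\bigr)\le Ct^{-1/2}\sum_x\xi(x).
\]
These bounds and their counterparts for $1-\xi$ give (R4) and (R3). Now apply Theorem~\ref{thm:main} to a sequence of supposed counterexamples with $\varepsilon_k\to0$.
\end{proof}

\subsection{The Neuhauser--Pacala model and its dual}
Let $\mathcal N=\{\pm1,\dots,\pm r\}$, and let $f$ be the fraction of sites in $x+\mathcal N$ whose type differs from that of $x$. In the model of Neuhauser and Pacala~\cite{NP} with equal fecundities, a site of type $i$ flips at rate $f(1-f+\alpha_if)$. For $\alpha_0,\alpha_1\ge1/2$ this rate is increasing in $f$, so the model is attractive. Corollary~\ref{cor:spin} gives the following.

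\begin{cor}\label{cor:NP}
For every $r\geq1$ there is $\varepsilon>0$ such that the one-dimensional Neuhauser--Pacala model has no coexisting stationary law when $|\alpha_0-1|+|\alpha_1-1|\le\varepsilon$. If also $\alpha_0=\alpha_1$, the model is diffusive.
\end{cor}

For $r\ge2$, coexistence holds when $\alpha_0=\alpha_1$ is small~\cite{NP}. The symmetric model therefore has a phase transition.

Next consider a finite set $A_t\subset\Z$ of particles. A particle at $x$ jumps at rate $1$ to a uniformly chosen site of $x+\mathcal N$. At rate $\beta$ it places two new particles on a uniformly chosen pair of distinct sites of $x+\mathcal N$. Two particles on the same site annihilate.

\begin{cor}\label{cor:barw}
For every $r\ge1$ there is $\beta_0>0$ such that, for $\beta\le\beta_0$, this process dies out almost surely from every finite initial state with an even number of particles.
\end{cor}

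\begin{proof}
Consider the spin system in which site $x$ copies a uniformly chosen neighbor at rate $1$, and at rate $\beta$ replaces $\xi(x)$ by $\xi(x)+\xi(y)+\xi(z)$ modulo $2$, for a uniformly chosen pair of distinct neighbors. With $j$ disagreeing neighbors, its flip rate is $j/(2r)+\beta j(2r-j)/\binom{2r}2$. This is increasing in $j$ for $\beta\le1/2$. By Corollary~\ref{cor:spin}, the system is diffusive for small $\beta$.

The two generators act in the same way on $(-1)^{|\xi\cap A|}$, which gives the usual cancellative duality~\cite{NP,SS}. If $\xi_0$ consists of independent fair bits, then
\[
\P(A_t=\emptyset)=\E\bigl[(-1)^{|\xi_0\cap A_t|}\bigr]=\E\bigl[(-1)^{|\xi_t\cap A_0|}\bigr].
\]
The right side tends to $1$ by Definition~\ref{def:phases}(a), since $|A_0|$ is even.
\end{proof}

\begin{remark}
Our proof needs monotonicity and bounded interfaces. It does not cover the rebellious voter model of~\cite{SS}, which is not attractive. Nor does it cover the lattice diffusions of~\cite{BEM}, whose interfaces are unbounded. Equation~\eqref{eq:balancing} is the continuum version of the latter.
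\end{remark}

\section{Proof of Theorem~\ref{thm:spde}}\label{sec:spde}

Write $\P^b$ for the law of the solution of~\eqref{eq:spde}. Put $a(u)=\sigma(u)u(1-u)$ and $\sigma_*=\min\sigma$. Let $G_t$ denote both the heat kernel and the heat semigroup of $\frac12\Delta$. Constants in this section may depend on $\sigma$.

A well-posed martingale problem defines a strong Markov process, and its solutions may be concatenated at stopping times~\cite[Chapter~4]{EK}. Uniqueness also gives the invariances in (P1) and shows that $0$ and $1$ are absorbing. The paths are continuous. Finiteness of $S_t$ is proved below.

For (P2), approximate the drift and noise coefficients uniformly by Lipschitz functions that vanish at $0$ and $1$. Solutions driven by the same noise are then ordered, and they form a tight family whose limit points solve~\eqref{eq:spde}; see~\cite{Shiga94} and~\cite[Section~1]{MMQ}. By uniqueness, any joint limit is the required coupling.

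For (P3), let $u$ be the superposition. Before $\tau$, at each point at most one $v^i$ lies in $(0,1)$, and $u$ then equals that $v^i$. Hence $g(u)=\sum_ig(v^i)$ for every $g$ that vanishes at $0$ and $1$. This applies to the drift and to $a$. The martingales of the $v^i$ are orthogonal, so $u$ solves the martingale problem up to $\tau$. Uniqueness gives (P3), with $\rho=1$.

The next four statements concern $b=0$. They also apply to $1-u$, which solves an equation of the same form. The first is proved in the appendix.

\begin{lemma}\label{lem:support}
For every $u\in\C$,
\[
\P^0_u(u_1\not\equiv0\text{ on }[0,1])\le C\int e^{-|x|}u(x)\,dx .
\]
If $u=0$ on $[-3,4]$, the same bound holds for the event that $u_t\not\equiv0$ on $[0,1]$ for some $t\le1$.
\end{lemma}

Let $g_t(x,y)=\E^0_u[u_t(x)(1-u_t(y))]$. Let $B,B'$ be independent Brownian motions started from $x,y$, and let $\lt_t=\int_0^t\delta_0(B_s-B'_s)\,ds$ be their collision local time.

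\begin{lemma}\label{lem:twopoint}
For $t\ge1$,
\begin{gather}
g_t(x,y)\le\E\bigl[u(B_t)(1-u(B'_t))e^{-\sigma_*\lt_t}\bigr],\label{eq:FK}\\
\E\bigl[e^{|B_t-x|/\sqrt t}\,e^{-\sigma_*\lt_t}\bigr]\le C(1+|x-y|)^2\,t^{-1/2}.\label{eq:localtime}
\end{gather}
If $u=H$, then $\iint_{x>y}g_t(x,y)\,dx\,dy\le C\sqrt t$.
\end{lemma}

\begin{proof}
Write $\E^0_u[a(u_s(z))]=V(s,z)g_s(z,z)$, where $V$ is deterministic and $\sigma_*\le V\le\|\sigma\|_\infty$. The mild form of the equation gives
\[
g_t(x,y)=G_tu(x)\,G_t(1-u)(y)-\int_0^t\!\!\int G_{t-s}(x-z)G_{t-s}(y-z)V(s,z)g_s(z,z)\,dz\,ds .
\]
This linear equation has a unique bounded solution, by Gronwall's lemma with the kernel $(t-s)^{-1/2}$. The solution is given by the Feynman--Kac formula with weight $\exp(-\int_0^tV(t-s,B_s)\,d\lt_s)$. This proves~\eqref{eq:FK}.

Let $Z=B-B'$ and $d=x-y$. The local time of a Brownian bridge satisfies~\cite{BS}
\[
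\P(\lt_t>h\mid Z_t=z)=\exp\Bigl(-\frac{(|d|+|z|+2h)^2-(z-d)^2}{4t}\Bigr),\qquad h\geq0.
\]
Thus $\P(\lt_t\le h\mid Z_t=z)\le(|d|+h)(|d|+h+|z-d|)/t$. Integrating against $\sigma_*e^{-\sigma_*h}\,dh$ gives
\[
\E[e^{-\sigma_*\lt_t}\mid Z_t]\le C(1+|d|)^2(1+|Z_t-d|)/t .
\]
Since $B+B'$ is independent of $Z$, we obtain~\eqref{eq:localtime}.

Now take $u=H$, and integrate~\eqref{eq:FK} over $y$ with $d>0$ fixed. The result is at most $\E[(1-Z_t)_+e^{-\sigma_*\lt_t}]$. The event $0\le Z_t\le1$ contributes at most $1$ to the integral over $d$. For $z<0$ the bridge formula gives $\E[e^{-\sigma_*\lt_t}\mid Z_t=z]\le C(1+d+|z|)/t$. The remaining contribution is therefore at most
\[
\frac Ct\int_0^\infty\!\!\int_0^\infty(1+z)(1+d+z)\,G_{2t}(d+z)\,dz\,\mathrm dd\le C\sqrt t.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:impure}
Let $t\ge16$, and let $p_j$ be the $\P^0_u$-probability that $u_t$ is not pure on $[j,j+1]$. Then
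\begin{equation}\label{eq:pointwise}
p_j\le Ct^{-1/2}\,\|G_{(t-1)/2}u\|_\infty .
\end{equation}
If $\psi>0$ and $\log\psi$ is Lipschitz with constant $t^{-1/2}$, then
\begin{equation}\label{eq:weighted}
\sum_{j\in\Z}\psi(j)\,p_j\le Ct^{-1/2}\int\psi u .
\end{equation}
\end{lemma}

\begin{proof}
Put $e_j(x)=e^{-|x-j|}$. By Lemma~\ref{lem:support}, the conditional probability given $\F_{t-1}$ is at most $C$ times the smaller of $\int e_ju_{t-1}$ and $\int e_j(1-u_{t-1})$. These two numbers add up to $2$, so the smaller one is at most their product. Hence
\[
p_j\le C\iint e_j(x)e_j(y)\,g_{t-1}(x,y)\,dx\,dy .
\]
For~\eqref{eq:pointwise}, keep only the local time up to $(t-1)/2$ in~\eqref{eq:FK}, apply the Markov property at that time, and use~\eqref{eq:localtime}.

For~\eqref{eq:weighted}, note that $\sum_j\psi(j)e_j(x)e_j(y)\le C\psi(x)e^{-|x-y|/2}$ and $\psi(x)\le\psi(B_{t-1})e^{|B_{t-1}-x|/\sqrt t}$. Translation invariance and~\eqref{eq:localtime} give
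\[
\int\psi(x)\,g_{t-1}(x,x-d)\,dx\le C(1+|d|)^2\,t^{-1/2}\int\psi u .
\]
It remains to integrate against $e^{-|d|/2}$.
\end{proof}

\begin{prop}\label{prop:neutral}
The solution with $b=0$ satisfies all the conditions in the definition of a neutral system.
\end{prop}

\begin{proof}
The mean is $G_tu$. Condition (R4) follows from~\eqref{eq:pointwise}. Condition (R3) follows from~\eqref{eq:weighted} with $\psi=1$, applied to $u$ or to $1-u$.

We turn to (R1). Summing the second bound of Lemma~\ref{lem:support} over unit intervals shows that $S_1$ has exponential tails. By monotonicity, the increment $R_{s+t}-R_s$ is stochastically at most $1+R_t$ given $\F_s$. The same holds for running maxima, and similarly for $-L$. In particular $\|S_{16}\|_4<\infty$.

For $t\ge16$ and $y\ge0$, apply~\eqref{eq:weighted} with $\psi(x)=1\wedge e^{(x-y)/\sqrt t}$. If $u_t$ is pure on a half-line $[y',\infty)$, then it vanishes there, because $\int_0^\infty u_t<\infty$. Thus $\P^0_H(R_t>y+1)\le Ce^{-y/\sqrt t}$, and $\|(R_t)_+\|_4\le C\sqrt t$ for all $t\geq1$. Binary expansion of the integer part of $s$ gives
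\[
\sup_{s\le2^n}R_s\le1+\sum_{j=0}^n\max_{i<2^{n-j}}\bigl(R_{(i+1)2^j}-R_{i2^j}\bigr)_++\max_{i<2^n}\sup_{s\le1}(R_{i+s}-R_i)_+ .
\]
The $L^4$ norm of the right side is at most $C\sum_{j\le n}2^{(n-j)/4}2^{j/2}\le C2^{n/2}$. The same bound holds for $-L$, and (R1) follows.

For (R2), fix $h,\varepsilon\in(0,1)$ and let $v=u_{(1-h)t}$ under $\P^0_H$. Choose $y$ such that $\int_y^\infty v=\int_{-\infty}^y(1-v)=:m$. The last assertion of Lemma~\ref{lem:twopoint} gives $\E[m^2]\le C\sqrt t$. Apply~\eqref{eq:weighted} from the state $v$, over the time $ht$, with $\psi(x)=1\wedge\exp((x-y-\varepsilon\sqrt t)/\sqrt{ht})$. This gives
\[
\P^0_H\bigl(R_t>y+\varepsilon\sqrt t+1\bigr)\le C\bigl(\E[m]/\sqrt{ht}+e^{-\varepsilon/\sqrt h}\bigr).
\]
The analogous bound holds for $L_t$. Letting $t\to\infty$ and then $h\to0$ proves (R2).

Finally, $\P^0_H(L_t>x)\le G_tH(x)\le\P^0_H(R_t>x)$. With (R2), this shows that $R_t/\sqrt t$ is asymptotically standard normal.
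\end{proof}

\begin{lemma}\label{lem:girsanov}
Fix $\Lambda$ and $t$. There is $C$ such that the following holds whenever $\|b\|_\infty\le1$, $(b,\sigma)$ is well posed and $I(u)\subset[-\Lambda,\Lambda]$. For $n\geq1$, $Q=n\|b\|_\infty^2/\sigma_*$ and every event $F$ determined by $(u_s)_{s\le t}$,
\begin{gather*}
|\P^b_u(F)-\P^0_u(F)|\le C/n+(e^Q-1)^{1/2},\\
\P^0_u(F)\le C/n+e^{Q/2}\,\P^b_u(F)^{1/2}.
\end{gather*}
Moreover, $\P^b_u(F)=0$ if $\P^0_u(F)=0$.
\end{lemma}

\begin{proof}
We have $\E^b_u[u_s]\le e^sG_su$ and $\E^b_u[1-u_s]\le e^sG_s(1-u)$. Hence $A_t=\int_0^t\int u_s(1-u_s)\,dx\,ds$ has expectation at most $C$. The time $T_n$ at which $A$ reaches $n$ thus satisfies $\P^b_u(T_n\le t)\le C/n$, and the same holds for $b=0$.

Under $\P^0_u$, let $M$ be the stochastic integral of $b(u_s)\sqrt{u_s(1-u_s)/\sigma(u_s)}$ against $W$, up to $T_n\wedge t$. Its quadratic variation is at most $Q$. By Girsanov's theorem and uniqueness, $Y=\exp(M-\frac12[M])$ is the density of $\P^b_u$ up to $T_n\wedge t$. Also $\E^0_u[Y^2]\le e^Q$ and $\E^0_u[Y^{-1}]\le e^Q$. Apply the Cauchy--Schwarz inequality to $F\cap\{T_n>t\}$ to obtain the two bounds. For the last assertion let $n\to\infty$.
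\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spde}]
Let $\|b\|_\infty\le1$. By Lemma~\ref{lem:girsanov}, $S_t<\infty$ almost surely under $\P^b_H$.

For (P4), monotonicity lets us assume that $u$ is supported in $[-1,2]$, with mass $m\ge\delta$. By~\eqref{eq:pointwise},
\[
\P^0_u(u_t\equiv1\text{ on }[-A,A])\ge G_tu(0)-C(A+1)m/t\ge c\,\delta\,t^{-1/2}
\]
for a large $t$ depending on $A$. The second bound in Lemma~\ref{lem:girsanov}, with $n$ large, transfers this to $\P^b_u$. The other type is treated in the same way. Thus $\P^b$ is a system.

If no $s_0$ existed, there would be counterexamples $b_k$ with $\|b_k\|_\infty\to0$. The first bound in Lemma~\ref{lem:girsanov} gives $\P^{b_k}\to\P^0$. This contradicts Theorem~\ref{thm:main} and Proposition~\ref{prop:neutral}. The symmetric case follows from the observation after Definition~\ref{def:phases}.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

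\subsection{Consequences of monotonicity}
Norms of $S_t$ are taken under $\P_H$. By gluing two couplings from (P2) along their common marginal, we can also couple three ordered initial states in order.

\begin{lemma}\label{lem:monotone}
Every system has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $I(u)\subset[x,y]$, then the distance by which the interface gets beyond $y$ during $[0,t]$ is stochastically at most $S_t+2$. The same holds on the left of $x$. Consequently $\|S_{nt}\|_4\le7n\|S_t\|_4$ for integers $n\geq1$.
\item If $m\ge4\rho$ is an integer and $u$ is pure on $[-m,m]$, then
\[
\P_u(u_t\text{ is not pure on }[-m/2,m/2])\le2\,\P_H(S_t>m/4).
\]
\item If $\ell\ge4\rho$ is an integer and $\P_H(S_{\ell^2}>10\ell)\le\frac12$, then $\|S_{\ell^2}\|_4\le C\ell$, with an absolute constant $C$.
\item Under $\P_H$, for $t,t'\ge0$, there is on an enlarged space a copy $R'$ of $R_{t'}$ that is independent of $\F_t$ and satisfies $|R_{t+t'}-R_t-R'|\le w_t+2$.
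\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $u=0$ on $[y,\infty)$, then $u\le H(\cdot-\lceil y\rceil)$. If $u=1$ there, then $u\ge H(\lceil y\rceil+1-\cdot)$. Apply (P1) and (P2), and argue in the same way on the left. For the last bound, add the displacements on both sides over $n$ time intervals and use $S_t\ge1$.

(ii) The state $u$ lies below $v=H(\cdot+m)+H(m-\cdot)$ or above $1-v$. Each of these is a superposition of a front and a reflected front. If neither piece spreads by more than $m/4$, then (P3) applies up to time $t$ and $[-m/2,m/2]$ stays pure.

(iii) At the first time that $R$ exceeds $11j\ell$, it is at most $11j\ell+\rho$, by (P1). By the strong Markov property and (P2), it then exceeds $11(j+1)\ell$ before time $\ell^2$ with probability at most $1/2$. The same holds for $-L$. Hence $\P_H(S_{\ell^2}>11j\ell)\le2^{1-j}$.

(iv) We have $H(\cdot-\lfloor L_t\rfloor+1)\le u_t\le H(\cdot-\lceil R_t\rceil)$. Given $\F_t$, the increment $R_{t+t'}-R_t$ therefore lies stochastically between $R'-w_t-2$ and $R'+1$. Use the conditional quantile coupling.
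\end{proof}

\subsection{The Brownian voter model}

\begin{lemma}\label{lem:abm}
There is an absolute constant $C_0$ such that, for $D\in[\frac12,2]$ and every step function $\eta_0$:
\begin{enumerate}[label=(\roman*)]
\item $\E[\eta_t(x)]=G_{Dt}\eta_0(x)$;
\item $\P(I(\eta_t)\cap[-1,1]\ne\emptyset)\le C_0t^{-1/2}$;
\item if $I(\eta_0)$ has diameter $a$, then $\P(\#I(\eta_t)\ge3)\le C_0a^3t^{-3/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Start coalescing Brownian motions $Y_1\le\dots\le Y_n$ from the jumps of $\eta_0$, and let $\epsilon_i=\pm1$ be the signs of these jumps. Then
\[
\eta_t(x)=\eta_0(-\infty)+\sum_i\epsilon_i\1\{Y_i(t)\le x\}
\]
is a Brownian voter model, which gives (i). Coalescing Brownian motions started from any set have density at most $(\pi Dt)^{-1/2}$ at time $t$~\cite{SSS}, which gives (ii).

For (iii), let $N$ be the number of distinct points $Y_i(t)$, and let $a_i$ be the initial gaps. Two particles at distance $a$ have not met by time $t$ with probability $\Phi(a)=\int_{-a}^aG_{2Dt}(x)\,dx$. Since $\1\{N\ge3\}\le N-1-\1\{N\ge2\}$,
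\[
\P(N\ge3)\le\sum_i\Phi(a_i)-\Phi(a)\le\Phi'(0)\,a-\Phi(a)\le C_0a^3t^{-3/2}.\qedhere
\]
\end{proof}

\section{Scaling limits of regular sequences}\label{sec:limit}

In this section $(\P^k,\ell_k)$ is regular. A hat denotes diffusive rescaling by $\ell_k$. For example, $\hat u_t=u_{t\ell_k^2}(\ell_k\,\cdot)$ and $\hat R_t=R_{t\ell_k^2}/\ell_k$. By (R1) and Lemma~\ref{lem:monotone}(i), $\hat S_t$ is bounded in $L^4$ for large $k$, for every $t$.

\begin{lemma}\label{lem:onefront}
Every subsequence has a further subsequence, and constants $\lambda\in\R$ and $D\ge0$, for which the following holds. For all initial fronts with $\hat L_0,\hat R_0\to0$, the pair $(\hat L,\hat R)$ converges in law, locally uniformly, to $(Y,Y)$, where $Y_t=\lambda t+\sqrt DB_t$. Under $\P^k_H$, the first two moments of $\hat L_t$ and $\hat R_t$ converge to those of $Y_t$.
\end{lemma}

\begin{proof}
Start from $H$, and fix $T,\varepsilon>0$ and $h\in(0,1]$. By (R2), the rescaled widths at the times $jh\le T$ tend to zero. By (R1) and Lemma~\ref{lem:monotone}(i), outside an event of limiting probability at most $C(1+T)h\varepsilon^{-4}$,
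\[
\hat L_{jh}-\varepsilon\le\hat L_t\le\hat R_t\le\hat R_{jh}+\varepsilon\qquad\text{whenever }jh\le T,\ t\in[jh,(j+1)h].
\]
Hence $(\hat L,\hat R)$ is tight, and every limit is of the form $(Y,Y)$ with $Y$ continuous. By Lemma~\ref{lem:monotone}(iv) and (R2), $Y$ has stationary independent increments. It is therefore a Brownian motion with drift. The moments converge because of the $L^4$ bound.

A general initial front as in the statement lies between two translates of $H$ by $o(\ell_k)$. Couple the three processes in order. The edges of the two outer processes are ordered and have the same limit law. They therefore coincide in every joint limit, and so do the edges of the middle process.
\end{proof}

When the conclusion of Lemma~\ref{lem:onefront} holds along the whole sequence, we say that the sequence has \emph{parameters} $(\lambda,D)$.

\begin{prop}\label{prop:abm}
Suppose that the parameters are $(0,D)$ with $D>0$. If $\hat u_0$ converges to a step function $\eta_0$ and $t_k\to t>0$, then $\hat u_{t_k}$ converges in law to $\eta_t$ in the metric~\eqref{eq:metric}.
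\end{prop}

\begin{proof}
We use induction on the number $n$ of jumps. The case $n=0$ is trivial, and $n=1$ follows from Lemma~\ref{lem:onefront} and reflection.

For $n\ge2$, the initial state is a superposition of $n$ fronts and reflected fronts of width $o(\ell_k)$. Run them independently as in (P3). By Lemma~\ref{lem:onefront} and Skorokhod's representation theorem, we may assume that their edges converge almost surely, locally uniformly, to $n$ independent Brownian motions. Let $\tau$ be the first meeting time of these. Brownian motions cross as soon as they meet, so the rescaled stopping time $\tau_k$ of (P3) converges to $\tau$. Almost surely $\tau\ne t$, and exactly one pair meets at time $\tau$. On $\{\tau>t\}$ the assertion follows.

On $\{\tau<t\}$, condition on the past at time $\tau_k$. The state is then a superposition of one island and $n-2$ fronts and reflected fronts. All have width $o(\ell_k)$, and their rescaled positions converge to distinct points. Apply (P3) to these pieces for a small rescaled time $h$. By (R3), the island disappears with probability tending to one. By (R1) and Lemma~\ref{lem:monotone}(i), no piece spreads by more than $h^{1/4}$, except with limiting probability $O(h)$.

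We can therefore choose $h_k\to0$ so that $\hat u_{\tau_k+h_k}$ converges in conditional probability to $\eta_\tau$, which has $n-2$ jumps. The induction hypothesis, the strong Markov property and dominated convergence complete the proof.
\end{proof}

We now introduce the inequalities that will be passed from scale to scale. They involve a constant $K\geq4$, which is fixed in the next proposition.

\begin{definition}\label{def:good}
A dyadic scale $\ell\ge4\rho$ is \emph{good} for a system if
\begin{enumerate}[label=(G\arabic*)]
\item $\P_H(S_{\ell^2}>10\ell)\le\frac12$;
\item $\P_u(u_{K^2\ell^2}\text{ is not constant})\le\frac12$ for every island with $w(u)\le\ell$;
\item $\gamma(\ell,K^2\ell^2)\le\frac12$;
\item $\E_u\bigl[w_{K^2\ell^2}^{5/2}\bigr]\le\frac1{12}\ell^{5/2}$ for every front with $w(u)\le\ell$.
\end{enumerate}
It is \emph{very good} if these hold with their right sides divided by four.
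\end{definition}

The exponent in (G4) lies between $2$ and $3$. We use $5/2<3$ to prove (G4), and $5/2>2$ when we apply it in Section~\ref{sec:scales}.

\begin{prop}\label{prop:good}
There is an absolute integer constant $K$ with the following property. If a regular sequence has parameters $(0,D)$ with $D\in[\frac12,2]$, then $\ell_k$ is very good for $\P^k$ for all large $k$.
\end{prop}

\begin{proof}
It suffices to check each inequality strictly in the limit, along an arbitrary sequence of admissible initial states. Condition (G1) follows from Lemma~\ref{lem:onefront}.

For (G2), translate the island. It then lies below a state whose rescaling converges to $\1_{[0,1]}$, or above one whose rescaling converges to $1-\1_{[0,1]}$. The empty interface is isolated in the Hausdorff metric. By Proposition~\ref{prop:abm}, the limiting probability of survival is at most the probability that two Brownian motions at distance one do not meet by time $K^2$. This is $O(1/K)$.

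For (G3) and (G4) we compare with step functions. Let $v$ be a state, and cut a window $J$ with integer endpoints into closed cells of length $\delta$, where $1/\delta$ is an integer. On $J$, let $\eta^-$ be the indicator of the union of the cells $Q$ with $v\equiv1$ on $\ell_kQ$. Let $1-\eta^+$ be the indicator of the union of the cells with $v\equiv0$ on $\ell_kQ$. Outside $J$ we will choose $\eta^\pm$ so that $\eta^-\le v(\ell_k\,\cdot)\le\eta^+$ everywhere.

Define $v^-\in\C_\Z$ by setting $v^-(i)=1$ exactly when $[i-1,i+1]\subset\ell_k\{\eta^-=1\}$. Define $v^+$ in the same way with the types exchanged. Then $v^-\le v\le v^+$. The states $v^\pm$ depend only on $k$ and $\eta^\pm$, and their rescalings converge to $\eta^\pm$. Since $\eta^\pm$ take finitely many values, Proposition~\ref{prop:abm} applies to $v^\pm$ uniformly. If $v=u_{h\ell_k^2}$, then for large $k$ and almost every $x\in J$,
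\begin{equation}\label{eq:sandwich}
\E[\eta^+(x)-\eta^-(x)]\le\gamma_k(\delta\ell_k,h\ell_k^2).
\end{equation}

For (G3), take $h=1$ and $J=[-\Lambda,\Lambda]$, with $\eta^-=0$ and $\eta^+=1$ outside $J$. Put $t=K^2-1$. Given $v$, monotonicity bounds the probability that $\hat u_{K^2}$ is pure on $[-1,1]$ from below by
\[
\P^k_{v^-}(\hat u_t\equiv1\text{ on }[-1,1])+\P^k_{v^+}(\hat u_t\equiv0\text{ on }[-1,1]).
\]
By Proposition~\ref{prop:abm} and Lemma~\ref{lem:abm}(i), (ii), this is at least
\[
1-2C_0t^{-1/2}-G_{Dt}(\eta^+-\eta^-)(0)-o(1).
\]
Take expectations and use~\eqref{eq:sandwich}. Then let $\delta\to0$, using (R4), and let $\Lambda\to\infty$. We obtain $\limsup_k\gamma_k(\ell_k,K^2\ell_k^2)\le2C_0(K^2-1)^{-1/2}$, which is small for large $K$.

For (G4), translate the front so that its interface lies in $[0,\ell_k+1]$. Take $h\in(0,1)$ and $J=[-1,2]$. By (R1), the interface of $v$ lies in $\ell_kJ$ except with limiting probability $O(h^2)$. On that event set $\eta^\pm=1$ to the left of $J$ and $\eta^\pm=0$ to its right. Couple the processes $u^-\le u\le u^+$ started from $v^-,v,v^+$. The functional $X(u)=\int_0^\infty u-\int_{-\infty}^0(1-u)$ is increasing and lies between $L(u)$ and $R(u)$. Hence, at all times,
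\[
w(u)\le R(u^+)-L(u^-)\le w(u^+)+w(u^-)+X(u^+)-X(u^-).
\]
Evaluate this after the rescaled time $t=K^2-h$. By Proposition~\ref{prop:abm} and Lemma~\ref{lem:abm}(iii), the conditional mean of $1\wedge w(\hat u^\pm_t)$ is at most $27C_0t^{-3/2}+o(1)$. By Lemma~\ref{lem:abm}(i) and uniform integrability, the conditional mean of $X(\hat u_t^+)-X(\hat u_t^-)$ is $\int(\eta^+-\eta^-)+o(1)$. Use~\eqref{eq:sandwich}, and let $\delta\to0$ and then $h\to0$. This gives
\begin{equation}\label{eq:threearm}
\limsup_k\E^k[1\wedge\hat w_{K^2}]\le54\,C_0K^{-3}.
\end{equation}

For $y\geq0$ we have $y^{5/2}\le K^{11/4}(1\wedge y)+y^{5/2}\1\{y>K^{11/10}\}$. By Lemma~\ref{lem:monotone}(i), for large $k$ the width $\hat w_{K^2}$ is at most $2$ plus the sum of two variables, each stochastically at most $\hat S_{K^2}$. By Lemma~\ref{lem:onefront}, $\hat S_{K^2}$ converges in law to $M=\sup_{s\le K^2}|\sqrt DB_s|$, and it is bounded in $L^4$. With~\eqref{eq:threearm} we get
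\[
\limsup_k\E^k\bigl[\hat w_{K^2}^{5/2}\bigr]\le54\,C_0K^{-1/4}+2\cdot4^{5/2}\,\E\bigl[M^{5/2};\,M\ge K^{11/10}/4\bigr].
\]
The right side tends to zero as $K\to\infty$, uniformly in $D\le2$. None of the final bounds involves the constant in (R1), so $K$ can be chosen to be absolute.
\end{proof}

From now on $K$ is fixed, and constants denoted by $C$ are absolute unless stated otherwise.

\section{Consequences of a range of good scales}\label{sec:scales}

Suppose that every dyadic scale in $[\ell_0,\ell^*)$ is good, where $\ell_0\ge4\rho$ is dyadic and $\ell^*>\ell_0$ is dyadic or infinite. Start from a front or an island. We observe the process at time steps adapted to its width. Put $\tau_0=0$, let $m_n$ be the smallest dyadic number that is at least $\max\{w_{\tau_n},\ell_0\}$, and set
\[
\tau_{n+1}=\tau_n+K^2m_n^2 .
\]
We stop the construction as soon as $m_n\ge\ell^*$. By (G1) and Lemma~\ref{lem:monotone}(i), (iii), on $\{m_n<\ell^*\}$ we have
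\begin{equation}\label{eq:step}
\E\Bigl[\sup_{\tau_n\le t\le\tau_{n+1}}w_t^4\,\Big|\,\F_{\tau_n}\Bigr]\le Cm_n^4 .
\end{equation}

\begin{lemma}\label{lem:width}
For $t\geq0$ and $0<y\le\ell^*/2$,
\begin{equation}\label{eq:width}
\P_H\Bigl(\sup_{s\le t}w_s>y\Bigr)\le C\Bigl(1+\frac t{\ell_0^2}\Bigr)\Bigl(\frac{\ell_0}y\Bigr)^{5/2}.
\end{equation}
If $\ell^*=\infty$, then Definition~\ref{def:phases}(c) holds.
\end{lemma}

\begin{proof}
Start from a front. If $m_{n+1}>\ell_0$, then $m_{n+1}\le2w_{\tau_{n+1}}$. Since $2^{5/2}<6$, condition (G4) gives
\[
\E\bigl[m_{n+1}^{5/2};\,m_{n+1}>\ell_0\mid\F_{\tau_n}\bigr]\le\tfrac12m_n^{5/2}\qquad\text{on }\{m_n<\ell^*\}.
\]
Group the steps into cycles. A cycle begins at step $0$ and at every step with $m_n=\ell_0$. Consider a cycle that begins at step $n$ with $m_n=m$. Given the past, the expectation of $m_{n+i}^{5/2}$, on the event that step $n+i$ belongs to this cycle, is at most $2^{-i}m^{5/2}$. Let $\bar w$ be the largest width during the cycle, and let $\Theta$ be its duration. By~\eqref{eq:step} and Minkowski's inequality, conditionally on the past,
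\begin{equation}\label{eq:cycle}
\E[\bar w^{5/2}]\le Cm^{5/2},\qquad\E[\Theta^{5/4}]\le Cm^{5/2}.
\end{equation}

Under $\P_H$ every cycle begins with $m=\ell_0$, and at most $1+t/\ell_0^2$ cycles begin by time $t$. The construction cannot stop before the width has exceeded $\ell^*/2$. A union bound gives~\eqref{eq:width}.

Now let $\ell^*=\infty$ and start from any front $u$. The cycles cover the time axis. For each $j\geq0$, at most one cycle begins in $(t-(j+1)\ell_0^2,\,t-j\ell_0^2]$. If it is still running at time $t$, its duration is at least $j\ell_0^2$. Treating the first cycle separately, we obtain from~\eqref{eq:cycle}
\[
\P_u(w_t>y)\le C_u\,y^{-5/2}+C_{\ell_0}\sum_{j\ge0}\min\{y^{-5/2},j^{-5/4}\}\le C'_u\,y^{-1/2}.\qedhere
\]
\end{proof}

The diffusion constant changes from one scale to the next, but the changes are summable. Let $\varsigma(\ell)$ be the standard deviation of $R_{\ell^2}/\ell$ under $\P_H$.

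\begin{lemma}\label{lem:variance}
For dyadic $\ell_1,\ell$ with $\ell_0\le\ell_1\le\ell\le\ell^*$,
\[
|\varsigma(\ell)-\varsigma(\ell_1)|\le C(\ell_0/\ell_1)^{1/16}.
\]
\end{lemma}

\begin{proof}
Let $\ell\in[\ell_0,\ell^*)$ be dyadic. Put $\theta=\ell_0/\ell$ and $\bar w=\sup_{s\le4\ell^2}w_s$. By~\eqref{eq:width}, $\P_H(\bar w>\theta^{1/10}\ell)\le C\theta^{1/4}$. Also $\|\bar w\|_4\le C\ell$ by (G1) and Lemma~\ref{lem:monotone}. H\"older's inequality gives $\|\bar w+2\|_2\le C\theta^{1/16}\ell$.

By Lemma~\ref{lem:monotone}(iv), $R_{4\ell^2}$ differs from a sum of four independent copies of $R_{\ell^2}$ by at most $3(\bar w+2)$. Hence $|\varsigma(2\ell)-\varsigma(\ell)|\le C\theta^{1/16}$. Sum over the dyadic scales.
\end{proof}

\begin{prop}\label{prop:regular}
Let $\ell_0$ be fixed and let $\ell_k\to\infty$ be dyadic. If every dyadic scale in $[\ell_0,\ell_k)$ is good for $\P^k$, then $(\P^k,\ell_k)$ is regular.
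\end{prop}

\begin{proof}
For (R1), apply (G1) and Lemma~\ref{lem:monotone}(i), (iii) at the dyadic scale in $(\sqrt t\,\ell_k/4,\sqrt t\,\ell_k/2]$. For (R2), let $\varepsilon\le1/2$. By~\eqref{eq:width} with $\ell^*=\ell_k$,
\[
\P^k_H(w_{t\ell_k^2}>\varepsilon\ell_k)\le C(1+t)\,\varepsilon^{-5/2}(\ell_0/\ell_k)^{1/2}\longrightarrow0 .
\]

For (R3), start from islands of width $o(\ell_k)$, so that $m_0=o(\ell_k)$. Fix $n$. By~\eqref{eq:step}, $(m_0+\dots+m_n)/\ell_k\to0$ in probability. With probability tending to one, the first $n$ steps are therefore all carried out and end before time $t\ell_k^2$. By (G2), each of them removes the island with conditional probability at least $1/2$. The limiting survival probability is at most $2^{-n}$, and $n$ is arbitrary.

For (R4) we go through scales in decreasing order. Fix $t>0$, an integer $n$, and a number $\theta=2^{-i}$ with $2K^2\theta^2\le t\wedge1$. For $1\le j\le n$ put
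\[
r_j=\theta^j\ell_k,\qquad t_j=t\ell_k^2-K^2\sum_{j<j'\le n}r_{j'}^2 .
\]
The intervals $[t_j-K^2r_j^2,\,t_j]$ are consecutive and lie in $[0,t\ell_k^2]$. For large $k$, all the scales $r_j$ are good. Condition (G3) is uniform in the initial state. Hence, except with probability $2^{-n}$, there is a first $j$ for which $u_{t_j}$ is pure on $[-r_j,r_j]$.

The time remaining after $t_j$ is at most $2K^2\theta^2r_j^2$. By Lemma~\ref{lem:monotone}(ii) and (R1), the state at time $t\ell_k^2$ is pure on $[-r_j/2,r_j/2]$, except with limiting conditional probability $C\theta^4$. Therefore
\[
\limsup_k\gamma_k(\theta^n\ell_k/2,\,t\ell_k^2)\le2^{-n}+C\theta^4 .
\]
Since $n$ can be large and $\theta$ small, (R4) follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:conclusion}

We first start the induction, and then treat the two ways in which it can end.

\begin{lemma}\label{lem:base}
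Let $\P^0$ be neutral and $\P^k\to\P^0$. Then $\varsigma_0(\ell)\to1$ as $\ell\to\infty$ along dyadic numbers. Moreover, there is $\ell_0$ such that each dyadic $\ell\ge\ell_0$ is good for $\P^k$ when $k$ is large, depending on $\ell$, and $\varsigma_k(\ell)\to\varsigma_0(\ell)$ as $k\to\infty$.
\end{lemma}

\begin{proof}
Every subsequential limit in Lemma~\ref{lem:onefront} for $\P^0$ has parameters $(0,1)$. Hence $\varsigma_0(\ell)\to1$, and by Proposition~\ref{prop:good} all dyadic scales from some $\ell_0$ on are very good for $\P^0$. Fix such a scale $\ell$.

Conditions (G1) and (G2) pass to $\P^k$ by convergence in total variation. By Lemma~\ref{lem:monotone}, (G1) gives fourth-moment bounds that are uniform in large $k$. Thus (G4) also passes to $\P^k$, and $\varsigma_k(\ell)\to\varsigma_0(\ell)$.

For (G3), let $u\in E$, $t=K^2\ell^2$ and $J=[-\ell,\ell]$. For an integer $\Lambda$, choose $u^-\le u\le u^+$ in $E$ that agree with $u$ on $[-\Lambda,\Lambda]$ and equal $0$ and $1$, respectively, outside $[-\Lambda-1,\Lambda+1]$. Uniformly in $u$,
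\begin{align*}
\P^k_u(u_t\text{ is pure on }J)&\ge\P^0_{u^-}(u_t\equiv1\text{ on }J)+\P^0_{u^+}(u_t\equiv0\text{ on }J)-o(1)\\
&\ge\E^0_{u^-}[u_t(0)]+1-\E^0_{u^+}[u_t(0)]-2\gamma_0(\ell,t)-o(1)\\
&\ge\tfrac34-\pi_t(\R\setminus[-\Lambda,\Lambda])-o(1).
\end{align*}
It remains to take $\Lambda$ large.
\end{proof}

\begin{lemma}\label{lem:diffusive}
If every dyadic $\ell\ge\ell_0$ is good and $\liminf_j\varsigma(2^j)>0$, then the system is diffusive.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:regular}, $(\P,2^j)$ is regular. The function $\gamma(r,\cdot)$ is nonincreasing by the Markov property, so (R4) gives part (a) of Definition~\ref{def:phases}. Part (b) follows from (R3), and part (c) is in Lemma~\ref{lem:width}.

By Lemma~\ref{lem:variance}, $\varsigma(2^j)^2$ converges to some $D>0$. Let $\lambda$ be the drift of a subsequential limit in Lemma~\ref{lem:onefront}. Condition (G1) at the scales $2^{i+j}$ gives $|\lambda|4^i\le C2^i$ for every $i$, so $\lambda=0$. Lemma~\ref{lem:onefront} and Proposition~\ref{prop:abm} now give (d) along dyadic scales. For general $\ell\to\infty$, pass to subsequences along which the ratio of $\ell$ to the preceding dyadic number converges, and use Brownian scaling.
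\end{proof}

\begin{lemma}\label{lem:invasive}
Suppose that $\E_H[S_T]<\infty$ for some $T>0$, and that $\E_H[L_T]>2$ or $\E_H[R_T]<-1$. Then the system is invasive.
\end{lemma}

\begin{proof}
We treat the first case; the second is the same with the types exchanged. Given the past, $L_{(n+1)T}-L_{nT}$ is stochastically at least $L_T-2$. The backward displacement of $L$ during $[nT,(n+1)T]$ is stochastically at most $S_T+2$. The strong law of large numbers and the Borel--Cantelli lemma give $\liminf L_t/t>0$ almost surely.

Choose an integer $A$ with $\P_H(\inf_tL_t>\rho-A)\ge1/2$. Let $F$ be the event that, on every bounded interval, $u_t\equiv1$ for all large $t$. Start from the superposition of $H(-\cdot-A)$ and $H(\cdot-A)$. With probability at least $1/4$, the two independent pieces never come within distance $\rho$ of each other, and both move away to infinity. By (P3), $F$ then has probability at least $1/4$.

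By (P2), (P4) and translation invariance, $\P_u(F)\ge c(\delta)>0$ whenever $\int_j^{j+1}u\ge\delta$ for some $j\in\Z$. From any initial state, $\P_{u_t}(F)=\P(F\mid\F_t)$ converges almost surely to $\1_F$. Outside $F$ we therefore have $\int_j^{j+1}u_t\to0$ for every $j$. This proves part (f) of Definition~\ref{def:phases}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that the theorem fails. Passing to a subsequence, we may assume that no $\P^k$ is diffusive or invasive. Take $\ell_0$ from Lemma~\ref{lem:base}. Let $\ell_k^*$ be the first dyadic scale from $\ell_0$ on that is not good for $\P^k$, with $\ell_k^*=\infty$ if there is none. By Lemma~\ref{lem:base}, $\ell_k^*\to\infty$.

Choose a dyadic $\ell_1\geq\ell_0$ so large that the bound in Lemma~\ref{lem:variance} is below $1/10$ and $|\varsigma_0(\ell_1)-1|<1/10$. Since $\varsigma_k(\ell_1)\to\varsigma_0(\ell_1)$, for large $k$ we have
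\begin{equation}\label{eq:Dcontrol}
\tfrac45\le\varsigma_k(\ell)\le\tfrac65\qquad\text{for all dyadic }\ell\text{ with }\ell_1\le\ell\le\ell_k^* .
\end{equation}
By Lemma~\ref{lem:diffusive}, $\ell_k^*$ must be finite for large $k$.

By Proposition~\ref{prop:regular}, the sequence $(\P^k,\ell_k^*)$ is regular. Along a further subsequence it has parameters $(\lambda,D)$, and $D\in[\frac12,2]$ by~\eqref{eq:Dcontrol}. If $\lambda=0$, then Proposition~\ref{prop:good} shows that $\ell_k^*$ is good for large $k$, contrary to its definition. If $\lambda\ne0$, put $T_k=(\ell_k^*)^2$. Both $\E^k_H[L_{T_k}]/\ell_k^*$ and $\E^k_H[R_{T_k}]/\ell_k^*$ converge to $\lambda$. By Lemma~\ref{lem:invasive}, $\P^k$ is invasive for large $k$, which is again a contradiction.
\end{proof}

\appendix
\section{The support estimate}

\begin{proof}[Proof of Lemma~\ref{lem:support}]
We follow the method of~\cite[Section~3]{Tribe}. Put $m=\int e^{-|x|}u(x)\,dx$. We may assume that $m$ is small. Let $(t_0,t_1)=(\frac12,1)$ for the first assertion and $(t_0,t_1)=(0,0)$ for the second. Set
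\[
Q=[t_0,2]\times[-2,3],\qquad Q'=[t_1,2]\times[0,1].
\]
In both cases $\E^0_u[u_t(x)]=G_tu(x)\le Cm\le1/4$ on $Q$. It suffices to show that the solution vanishes on $Q'$ except with probability $Cm$.

We first keep the solution away from $1$. Let $\zeta(t,x)=u_t(x)-G_tu(x)$. For $z=(t,x)$ and $z'=(t',x')$ in $Q$, put
\[
\kappa(s,y)=G_{t-s}(x-y)\1_{s<t}-G_{t'-s}(x'-y)\1_{s<t'} .
\]
Then $\iint\kappa^2\le C|z-z'|^{1/2}$. The bound $G_s^2\le Cs^{-1/2}G_s$ and the semigroup property give
\[
\iint\kappa(s,y)^2\,G_su(y)\,dy\,ds\le C\bigl(G_tu(x)+G_{t'}u(x')\bigr)\le Cm .
\]
Since $a(v)^6\le Cv$ on $[0,1]$, the inequalities of Burkholder and Jensen yield
\[
\E^0_u|\zeta(z)-\zeta(z')|^{12}\le C\Bigl(\iint\kappa^2\Bigr)^5\iint\kappa(s,y)^2\,G_su(y)\,dy\,ds\le Cm\,|z-z'|^{5/2}.
\]
In the same way $\E^0_u|\zeta(z)|^{12}\le Cm$. Kolmogorov's criterion gives $\E^0_u[\sup_Q|\zeta|^{12}]\le Cm$. Let $T$ be the infimum of the times $t\geq t_0$ at which $u_t$ exceeds $1/2$ somewhere on $[-2,3]$, and put $T=2$ if there is no such time before $2$. Then $\P^0_u(T<2)\le Cm$. On $[t_0,T)\times[-2,3]$ we have $a(u_t)\ge\sigma_*u_t/2$.

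Let $d\ge0$ be a smooth function on $Q$ whose zero set is $Q'$. Let $\chi$ be a smooth cutoff that equals $1$ on $[-1,2]$ and is supported in $(-2,3)$. For $\varepsilon\in(0,1)$ set $\phi=\Gamma\chi(x)(d+\varepsilon)^{-2}$. We have $|\partial_t\phi|+|\Delta\phi|\le C\Gamma(d+\varepsilon)^{-4}$, and $d$ is bounded below where $\chi\neq1$. For a large constant $\Gamma$, independent of $\varepsilon$, it follows that
\[
\partial_t\phi+\tfrac12\Delta\phi-\tfrac14\sigma_*\phi^2+\varepsilon^{-4}\1_{Q'}\le C\,\1_Q .
\]
Apply It\^o's formula on $[t_0,T]$ to
\[
F_t=\exp\Bigl(-\int u_t\,\phi(t,\cdot)\,dx-\varepsilon^{-4}\int_{t_0}^t\!\!\int u_s\,\1_{Q'}\,dx\,ds\Bigr).
\]
Its drift is at least $-C\int_{-2}^3u_t\,dx$. Hence
\[
1-\E^0_u[F_T]\le\E^0_u\int u_{t_0}\,\phi(t_0,\cdot)\,dx+C\iint_QG_tu(x)\,dx\,dt\le Cm .
\]
Here $\phi(t_0,\cdot)$ is bounded uniformly in $\varepsilon$ in the first case, and $u$ vanishes on the support of $\phi$ in the second. On the event that $T=2$ and the solution is not identically zero on $Q'$, continuity gives $F_T\to0$ as $\varepsilon\to0$. This event therefore has probability at most $Cm$.
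\end{proof}

\begin{thebibliography}{BMSV06}

\bibitem[AT00]{AT} S. Athreya and R. Tribe, \emph{Uniqueness for a class of one-dimensional stochastic PDEs using moment duality}, Ann. Probab. \textbf{28} (2000), 1711--1734.

\bibitem[AL87]{AL} M. Avellaneda and F.-H. Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. \textbf{40} (1987), 803--847.

\bibitem[BMSV06]{BMSV} S. Belhaouari, T. Mountford, R. Sun and G. Valle, \emph{Convergence results and sharp estimates for the voter model interfaces}, Electron. J. Probab. \textbf{11} (2006), 768--801.

\bibitem[BW13]{BW} F. Benitez and N. Wschebor, \emph{Branching and annihilating random walks: exact results at low branching rate}, Phys. Rev. E \textbf{87} (2013), 052132.

\bibitem[BEM07]{BEM} J. Blath, A. Etheridge and M. Meredith, \emph{Coexistence in locally regulated competing populations and survival of branching annihilating random walk}, Ann. Appl. Probab. \textbf{17} (2007), 1474--1507.

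\bibitem[BS02]{BS} A. N. Borodin and P. Salminen, \emph{Handbook of Brownian motion: facts and formulae}, 2nd ed., Birkh\"auser, 2002.

\bibitem[BG85]{BG} M. Bramson and L. Gray, \emph{The survival of branching annihilating random walk}, Z. Wahrsch. Verw. Gebiete \textbf{68} (1985), 447--460.

\bibitem[CT98]{CT} J. L. Cardy and U. C. T\"auber, \emph{Field theory of branching and annihilating random walks}, J. Stat. Phys. \textbf{90} (1998), 1--56.

\bibitem[CD95]{CD} J. T. Cox and R. Durrett, \emph{Hybrid zones and voter model interfaces}, Bernoulli \textbf{1} (1995), 343--370.

\bibitem[CMP10]{CMP} J. T. Cox, M. Merle and E. Perkins, \emph{Co-existence in the two-dimensional Lotka--Volterra model}, Electron. J. Probab. \textbf{15} (2010), 1190--1266.

\bibitem[CP07]{CP} J. T. Cox and E. Perkins, \emph{Survival and coexistence in stochastic spatial Lotka--Volterra models}, Probab. Theory Related Fields \textbf{139} (2007), 89--142.

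\bibitem[EK86]{EK} S. N. Ethier and T. G. Kurtz, \emph{Markov processes: characterization and convergence}, Wiley, 1986.

\bibitem[GY26]{GY} A. Gonz\'alez Casanova and J. Yang, \emph{From individual-based models to general stochastic reaction diffusion equations}, arXiv:2610.02669 (2026).

\bibitem[KT26]{KT} J. Koskela and O. Tough, \emph{Well-posedness for Wright--Fisher SPDEs with measurable drift}, arXiv:2609.23518 (2026).

\bibitem[Lig85]{Lig} T. M. Liggett, \emph{Interacting particle systems}, Springer, 1985.

\bibitem[MMQ11]{MMQ} C. Mueller, L. Mytnik and J. Quastel, \emph{Effect of noise on front propagation in reaction-diffusion equations of KPP type}, Invent. Math. \textbf{184} (2011), 405--453.

\bibitem[MMR21]{MMR} C. Mueller, L. Mytnik and L. Ryzhik, \emph{The speed of a random front for stochastic reaction-diffusion equations with strong noise}, Comm. Math. Phys. \textbf{384} (2021), 699--732.

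\bibitem[MT97]{MT} C. Mueller and R. Tribe, \emph{Finite width for a random stationary interface}, Electron. J. Probab. \textbf{2} (1997), no.~7.

\bibitem[NP99]{NP} C. Neuhauser and S. W. Pacala, \emph{An explicitly spatial version of the Lotka--Volterra model with interspecific competition}, Ann. Appl. Probab. \textbf{9} (1999), 1226--1259.

\bibitem[SSS17]{SSS} E. Schertzer, R. Sun and J. M. Swart, \emph{The Brownian web, the Brownian net, and their universality}, in Advances in disordered systems, random processes and some applications, Cambridge Univ. Press, 2017, 270--368.

\bibitem[Shi88]{Shiga88} T. Shiga, \emph{Stepping stone models in population genetics and population dynamics}, in Stochastic processes in physics and engineering, Reidel, 1988, 345--355.

\bibitem[Shi94]{Shiga94} T. Shiga, \emph{Two contrasting properties of solutions for one-dimensional stochastic partial differential equations}, Canad. J. Math. \textbf{46} (1994), 415--437.

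\bibitem[SS08]{SS} A. Sturm and J. M. Swart, \emph{Voter models with heterozygosity selection}, Ann. Appl. Probab. \textbf{18} (2008), 59--99.

\bibitem[Sud90]{Sud} A. Sudbury, \emph{The branching annihilating process: an interacting particle system}, Ann. Probab. \textbf{18} (1990), 581--601.

\bibitem[Swa13]{Swart} J. M. Swart, \emph{Noninvadability implies noncoexistence for a class of cancellative systems}, Electron. Commun. Probab. \textbf{18} (2013), no.~38.

\bibitem[Tri95]{Tribe} R. Tribe, \emph{Large time behavior of interface solutions to the heat equation with Fisher--Wright white noise}, Probab. Theory Related Fields \textbf{102} (1995), 289--311.

\end{thebibliography}

\end{document}
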